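\documentclass[a4paper,10pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[T1]{fontenc}

\newcommand{\F}{\mathbb{F}}
\newcommand{\fq}{\mathbb{F}_q}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\xx}{\mathcal X}
\newcommand{\yy}{\mathcal Y}
\newcommand{\PP}{\mathcal P}
\newcommand{\MM}{\mathcal M}
\newcommand{\NN}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\lcm}{lcm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title{Bounds for the rational torsion and the number of points on curves over finite fields}
\author{Claude}
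\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\xx$ be a curve of genus $g$ over $\fq$, with Jacobian $J$, and let $\ell$ be a prime not dividing $q$. We prove that every nonzero polynomial of degree $d$ over $\F_\ell$, evaluated at Frobenius, has rank at least $cg-1$ on $J[\ell]$, where $c>0$ depends only on $q$, $d$ and $\ell$. Hence the divisor class group of every curve over $\fq$ is generated by at most $(2-c_q)g+1$ elements, with $c_q>0$, and only finitely many curves over $\fq$ have all of their $\ell$-torsion rational. Such curves have at most $q^2+q+1$ rational points.
\end{abstract}

\section{Introduction}

Most applications of curves over finite fields rest on two finite objects, the set of rational points and the group of rational divisor classes. The first governs the length of Goppa's codes, and the second underlies curve-based cryptography. In secret sharing and in multiplication algorithms both must be controlled at once, and the torsion of the class group is a known obstacle \cite{CCX}.

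Consider a nonsingular, projective, geometrically irreducible curve $\xx$ of genus $g$ over $\fq$, with $N_1$ rational points and Jacobian $J$. For a prime $\ell$, two theorems of Weil give
\begin{equation}\label{weil}
N_1\le q+1+2g\sqrt q \qquad\text{and}\qquad \rk_\ell J(\fq)\le 2g .
\end{equation}
The first inequality has been improved for all curves of large genus by Ihara \cite{Ih} and by Drinfeld and Vl\u adu\c t \cite{DV}. For curves with a suitable embedding, it has been improved by St\"ohr and Voloch \cite{SV} and by Arakelian and Borges \cite{AB}.

Less is known about the second. If $\ell\nmid q-1$, the rank is at most $g$. If $\ell\mid q-1$, for instance if $\ell=2$ and $q$ is odd, the size of the class group is of help only when $\ell$ exceeds roughly $\sqrt q$. Further results on $2$-torsion, for hyperelliptic curves and for covers of the line, are in \cite{Co,BST}. For arbitrary curves we know of no bound better than $2g$, which is the one used in \cite{CCX}, nor of any proof that equality forces $g$ to be bounded. The closest result appears to be that of Elkies, Howe and Ritzenthaler \cite{EHR}, who, following Serre, bound the genus when the Frobenius eigenvalues lie in a given finite set. Their argument uses the eigenvalues as complex numbers, and does not apply to congruences.

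The starting point of this paper is the idea in \cite{AB} of working with several Frobenius images of a point at the same time. Here those images serve as the branch points of a cyclic cover of $\xx$ of degree $\ell$. A congruence satisfied by the Frobenius map $\Phi$ on most of $J[\ell]$ allows this cover to be defined over a parameter space of small degree, and the Hodge index theorem shows that the degree cannot be too small. The outcome is the following. If $P\in\F_\ell[T]$ is nonzero of degree $d$, and $P(\Phi)$ has rank $\kappa$ on $J[\ell]$, where $\ell\nmid q$, then
\begin{equation}\label{intro}
g\le C\,\max\{q,16\}^{2d}\,(\log\ell)^3\,(\kappa+1),
\end{equation}
with $C$ absolute (Theorem \ref{main}). There is no hypothesis on the gonality or on an embedding of $\xx$.

In particular, the coefficient $2$ in the second inequality of \eqref{weil} can be lowered for all curves of large genus, and equality implies $g=O(q^2)$. The method also bounds $N_1$ in terms of $q$ and the degree of the minimal polynomial of $\Phi$ on $J[\ell]$ (Theorem \ref{points}). It does not improve the first inequality of \eqref{weil} for an arbitrary curve, and we do not determine the best power of $q$ in \eqref{intro}.

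Several ingredients are classical. The use of the Hodge index theorem to count points goes back to Mattuck, Tate and Grothendieck \cite{Gr}, and covers with moving branch points to Kodaira and Parshin \cite{Pa}. The expansion of the theta function of a nodal curve is due to Beauville \cite{Be}; see also \cite{Al}. Combining large multiples of a point with Siu's inequality is familiar from \cite{DGH}.

Section 2 collects facts on heights, intersection numbers and theta functions. Section 3 constructs the covers and describes their degenerate fibres. Section 4 estimates the contribution of each degeneration and proves the main results. Section 5 gives examples that limit possible improvements.

\medskip
\noindent\textbf{Notation}
\begin{itemize}
\item $p$ is the characteristic of $\fq$, and $\ell\neq p$ is a prime.
\item $k$ is an uncountable algebraically closed field containing $\fq$. We regard $\xx$ and $J$ as varieties over $k$.
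\item $\Phi$ is the $k$-linear Frobenius endomorphism of $\xx$, of degree $q$, and also the endomorphism it induces on $J$.
\item For a curve of genus $G$, the theta divisor in $\Pic^{G-1}$ is $W$. That of $\xx$ is $W_\xx$, and $\Theta$ is its class on $J$.
\item $\rk_\ell A=\dim_{\F_\ell}A[\ell]$ for a finite abelian group $A$, and $(g)_m=g(g-1)\cdots(g-m+1)$.
\end{itemize}

\section{Preliminary results}

Let $C$ be a nonsingular projective curve over an algebraically closed field $\Omega$. Let $\yy$ be a smooth, projective, geometrically irreducible curve of genus $G$ over $\Omega(C)$. For a divisor $D$ of degree zero on $\yy$, with closure $\overline D$ in a nonsingular projective model over $C$, set
$$\|D\|^2=-\max_V\,(\overline D+V)^2,$$
where $V$ runs over the $\mathbb Q$-divisors supported on fibres. This does not depend on the model. The next statement consists of the Hodge index theorem and the intersection-theoretic formula for the N\'eron--Tate height; see \cite{Hr} and \cite[Ch.~III]{Lang}.

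\begin{thm}\label{NT}
We have $\|D\|^2\ge0$. If $D'$ is a divisor of degree $G-1$ and $h_W$ is a Weil height on $\Pic^{G-1}(\yy)$ attached to $W$, then
$$h_W(D'+nD)=\tfrac12 n^2\|D\|^2+O(n)\qquad(n\ge1).$$
\end{thm}

We shall need the following form of B\'ezout's inequality.

\begin{prop}\label{bezout}
Let $Y\to\xx^n$ be a generically finite morphism of degree $\nu$ from an irreducible projective variety, and let $A_i$ be the pullback of a point of the $i$-th factor. If $L$ is nef and $L\cdot\prod_{j\ne i}A_j\le e\nu$ for all $i$, then
$$L^{n-1}\cdot(A_1+\cdots+A_n)\le n!\,e^{n-1}\nu .$$
\end{prop}

\begin{proof}
Let $I$ be a set of $n-a$ indices, where $a\ge1$, and let $i\notin I$. Work on the generic fibre of $Y\to\xx^I$, which is integral of dimension $a$. If $t>0$ is rational and $L^a>at\,L^{a-1}A_i$ there, then $L-tA_i$ is big by Siu's inequality (\cite[Theorem 2.2.15]{Laz}, whose proof is valid over any field). Intersecting with the remaining $a-1$ nef classes $A_j$ gives $t\le e$. Thus $L^a\le ae\,L^{a-1}A_i$ on this fibre. Induction on $a$ gives $L^a\prod_{j\in I}A_j\le a!\,e^a\nu$. Take $a=n-1$ and sum over $I$.
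\end{proof}

Now let $\yy\to B$ be a projective flat family of connected nodal curves of genus $G$ over a smooth affine $k$-variety, with smooth generic fibre and a section through the smooth locus. The relative $\Pic^{G-1}$ is a quasi-separated algebraic space, smooth over $B$ \cite[\S\S8.3--8.4]{BLR}. The inverse of the determinant of cohomology is a line bundle $\OO(W)$ on it, with a canonical section $\theta$.

Let $z\in B$ have residue field $F$. Suppose that the fibre $\yy_z$ consists of copies $\xx_0,\ldots,\xx_{\ell-1}$ of $\xx_F$ and copies of $\mathbb P^1_F$, meeting at $F$-rational nodes. For an orientation $O$ of the dual graph, let $\PP_O$ be the component of $\Pic^{G-1}(\yy_z)$ on which the degree along each component $\Gamma$ is
$$g(\Gamma)-1+\#\{\text{edges directed into }\Gamma\}.$$
Write $O'\sim O$ if $\PP_{O'}=\PP_O$. Define
$$b_{O,a}:\PP_O\to\Pic^{g-1}(\xx),\qquad \MM\mapsto\MM|_{\xx_a}(-\text{nodes directed into }\xx_a).$$
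For $c=(c_a)\in J(k)^\ell$, put $W(O,c)=\sum_a(b_{O,a}+c_a)^*W_\xx$.

Fix a reference orientation. The torus $\T=\mathbb G_m^{\rm edges}$ acts on $\PP_O$ by rescaling the gluing maps, and the quotient is a product of Picard varieties of the $\xx_a$. We identify an orientation with a vector in $\{0,1\}^{\rm edges}$, and hence with a character of $\T$. Finally, let $\PP$ be a quasi-compact open subspace of $\Pic^{G-1}$ containing the generic fibre and all the $\PP_O$, and put $M=H^0(\PP,\OO(3W))$.

\begin{prop}\label{theta}
Given $O$, there are orientations $O^+,O^-\sim O$ and a $\T$-linearization of $\OO(W)$ on $\PP_O$ with the following property. For all $O'\sim O$ and all $c,c',c''\in J(k)^\ell$ with sum zero, the image of $M\otimes F$ in $H^0(\PP_O,\OO(3W))$ contains an eigenvector of weight $O^++O'+O^-$ whose divisor is
$$W(O^+,c)+W(O',c')+W(O^-,c'').$$
\end{prop}

\begin{proof}
Compute the determinant $\theta$ from the sequence
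$$0\to\MM\to\bigoplus_\Gamma\MM|_\Gamma\to\bigoplus_e\MM_e\to0,$$
where $e$ runs over the nodes. For $\tau\MM$, with $\tau\in\T$, the row of $e$ is evaluation on one branch minus $\tau_e$ times evaluation on the other. Expand by linearity in these rows. A choice of one branch at each node is an orientation $O'$. Its term is the determinant for the direct sum of the bundles $\MM|_\Gamma(-\text{incoming nodes})$, and it is zero unless each of these has Euler characteristic zero. Therefore
$$\theta(\tau\MM)=\sum_{O'\sim O}\tau^{O'}\theta_{O'}(\MM),\qquad \operatorname{div}\theta_{O'}=W(O',0).$$
The same sequence identifies the determinant lines of $\MM$ and $\tau\MM$, and this is the linearization.

For line bundles $a,a'$ of degree zero, bilinearity of the Deligne pairing \cite[Ch.~XIII, \S5]{ACG} gives an isomorphism
\begin{equation}\label{square}
t_a^*\OO(W)\otimes t_{a'}^*\OO(W)\otimes t_{(aa')^{-1}}^*\OO(W)\simeq\OO(3W),
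\end{equation}
up to a line bundle from the base, where $t_a$ denotes translation. It commutes with base change, and we normalize it to be the identity for trivial $a,a'$. Any $a,a'\in\Pic^0(\yy_z)(F)$ lift to the henselization of $B$ at $z$, and the formation of $M$ commutes with flat base change. Hence
\begin{equation}\label{triple}
\theta(\MM a)\,\theta(\MM a')\,\theta(\MM(aa')^{-1})
\end{equation}
lies in the image of $M\otimes F$.

By Rosenlicht's lemma on units of a product, \eqref{square} is $\T$-equivariant on $\Pic^0(\yy_z)^2\times\PP_O$ up to a character. Taking $a,a'$ trivial shows that the character is trivial. For fixed $a,a'$, an equivariant isomorphism is unique up to a scalar, because $\PP_O/\T$ is proper.

Choose $a,a'$ with restrictions $c,c'$ to the curves $\xx_0,\dots,\xx_{\ell-1}$, and replace them in \eqref{triple} by $\tau a,\tau'a'$. It follows that the image of $M\otimes F$ contains every value, and hence every coefficient, of the Laurent polynomial
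$$\sum_{O_1,O_2,O_3\sim O}\tau^{O_1-O_3}\,\tau'^{\,O_2-O_3}\,
\theta_{O_1}(\MM a)\,\theta_{O_2}(\MM a')\,\theta_{O_3}(\MM(aa')^{-1}).$$
Take a linear form that is injective on the orientations equivalent to $O$, and let $O^+$ maximize it and $O^-$ minimize it. The coefficient of $\tau^{O^+-O^-}\tau'^{\,O'-O^-}$ consists of the single term $(O_1,O_2,O_3)=(O^+,O',O^-)$. This is the required section.
\end{proof}

\section{Cyclic covers branched at Frobenius images}

We begin with an inequality for one-parameter families of covers. Let $\Omega\supseteq k$ be algebraically closed, and let $C$ be a nonsingular projective curve over $\Omega$. Let $p_1,\ldots,p_n:C\to\xx$ be distinct morphisms, where $n\ge1$. Let $u_1,\ldots,u_r\in\xx(\Omega)$ be distinct points, none of which equals a $p_i$ as a constant map.

Let $\yy\to\xx_{\Omega(C)}$ be a cyclic cover $y^\ell=f$ branched exactly at the $p_i$, and let $\gamma$ generate its Galois group. Suppose that $U_1,\ldots,U_r$ are $\Omega(C)$-rational points of $\yy$ above $u_1,\ldots,u_r$, and put
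\begin{equation}\label{U}
U=\sum_{s=1}^r(U_s-\gamma U_s).
\end{equation}

\begin{defi}
A point $t\in C$ is \emph{split} if no $p_i(t)$ equals a $u_s$, the divisor $\xx\times\{t\}$ splits into $\ell$ sheets in the cover, and all the $U_s$ specialize to the same sheet.
\end{defi}

Let $t$ be split, and let $x$ be one of the points $p_i(t)$. Since $f$, suitably normalized, restricts to an $\ell$-th power on $\xx\times\{t\}$, its orders along the graphs through $(x,t)$ add up to zero modulo $\ell$. In particular, there are at least two such graphs. Let $e_x$ be the least intersection multiplicity of two of them at $(x,t)$, and put
$$c(t)=\sum_x\frac1{e_x}.$$

\begin{prop}\label{hodge}
Let $\Delta=\sum_i\deg p_i$. Then
$$\|U\|^2\le 2r\Delta-2r^2\sum_{t\ {\rm split}}\frac1{c(t)}.$$
In particular, $\|U\|^2\le2r\Delta$ and $\sum_t1/c(t)\le\Delta/r$.
\end{prop}

\begin{proof}
Blow up points of $\xx\times C$ at which a curve $\{u_s\}\times C$ meets a graph, until the strict transforms are disjoint. Each blow-up lowers the self-intersection of that curve by one, and lowers its intersection with the sum of the graphs by at least one. Thus its strict transform $\overline u_s$ satisfies $\overline u_s^{\,2}\ge-\Delta$.

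Near a point of the section $\overline u_s$, the function $f$ is, up to $\ell$-th powers, a unit times a power of a local parameter of $C$. The exponent is divisible by $\ell$, because $U_s$ is rational. So the cover is \'etale near $\overline u_s$. The closures of the points $\gamma^aU_s$ are therefore disjoint, with self-intersection $\overline u_s^{\,2}$, and $\overline U^{\,2}\ge-2r\Delta$.

No split fibre has been altered so far. For each split $t$ and each $x$ as above, blow up $e_x$ times at the common point of the graphs through $(x,t)$. This attaches a chain $\Gamma_{x,1},\ldots,\Gamma_{x,e_x}$ to $\xx\times\{t\}$. The order of $f$ along each member is divisible by $\ell$, and the graphs meet only the last one. The divisor
$$\xx\times\{t\}+\sum_x\sum_{j=1}^{e_x-1}\Big(1-\frac j{e_x}\Big)\Gamma_{x,j}$$
has self-intersection $-\sum_xe_x\cdot e_x^{-2}=-c(t)$. The cover is \'etale near its support and trivial over it. Let $V_t$ be its lift to the sheet of the $U_s$.

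Resolve the singularities of the normalized cover, which lie away from all these curves. Then
$$(V_t-\gamma V_t)^2=-2c(t)\qquad\text{and}\qquad \overline U\cdot(V_t-\gamma V_t)=2r .$$
For $V=\sum_t\frac r{c(t)}(V_t-\gamma V_t)$ we obtain $(\overline U+V)^2=\overline U^{\,2}+2r^2\sum_t1/c(t)$. This proves the first assertion, and the last follows from $\|U\|^2\ge0$.
\end{proof}

Our covers all come from the following construction. Let $B$ be a smooth variety, and let $D=\sum a_ip_i$ be a combination of degree zero of morphisms $p_i:B\to\xx\setminus\{u_1\}$. Suppose that $\eta:B\to J$ is a morphism with $\ell\eta=[D]$. Let $\NN$ be the line bundle of class $\eta$ on $\xx\times B$, trivialized along $\{u_1\}\times B$. By the see-saw principle, $\NN^\ell$ has a unique rational section $\sigma$ with divisor $D$ that equals $1$ along $u_1$. The equation
\begin{equation}\label{root}
y^\ell=\sigma
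\end{equation}
defines a cyclic cover, with a point $U_1$ above $u_1$ given by $y=1$. At a point of $B$ where $\eta=0$ and the divisor $D$ vanishes, $\NN$ is trivial and $\sigma=1$, so the cover splits.

\medskip
From now on, fix integers $m,r\ge1$, distinct points $u_1,\ldots,u_r\in\xx(k)$, and a polynomial
$$P=\sum_{j\in S}a_jT^j\in\Z[T],\qquad 0\in S,\quad \ell\nmid a_j\ \text{ for } j\in S.$$
Let $\kappa$ be the rank of $P(\Phi)$ on $J[\ell]$. On $\xx^{2m}$, with coordinates $x_1,\ldots,x_m,x'_1,\ldots,x'_m$, consider
$$D=\sum_{i=1}^m\sum_{j\in S}a_j(\Phi^jx_i-\Phi^jx'_i).$$

Let $J'$ be the image of $(\ell,P(\Phi)):J\to J\times J$. The first projection $J'\to J$ is an \'etale isogeny of degree $\ell^\kappa$. Pull it back by $\sum(x_i-x'_i):\xx^{2m}\to J$. On this pullback, the second projection gives a morphism $\eta$ with $\ell\eta=[D]$. Remove the locus where some $\Phi^jx_i$ or $\Phi^jx'_i$ equals some $u_s$, and adjoin $\ell$-th roots $y_s$ of the values of $\sigma$ at $u_2,\ldots,u_r$. The result is a finite \'etale cover, of degree $\ell^{\kappa+r-1}$, of an open subset of $\xx^{2m}$.

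For each permutation $\rho$ of $\{1,\dots,m\}$, the diagonal $\{x'_{\rho(i)}=x_i\text{ for all }i\}$ lifts to this cover by taking $\eta=0$ and $y_s=1$. The $m!$ lifts meet where all the coordinates agree, so they lie in one irreducible component. Let $K$ be the function field of this component, and let $z_\rho$ be the generic points of the lifts. Then
\begin{equation}\label{nu}
\nu:=[K:k(\xx^{2m})]\le\ell^{\kappa+r-1}.
\end{equation}
Equation \eqref{root} defines a curve $\yy$ over $K$, of some genus $G$, with rational points $U_1,\ldots,U_r$.

Let $B$ be an affine open subset of this component that contains all the $z_\rho$, and on which the only coincidences among branch points have the form $\Phi^jx_i=\Phi^jx'_{i'}$. These two sections of $\xx\times B$ meet to order $q^j$ over the divisor $x_i=x'_{i'}$. Blow up their reduced intersection $q^j$ times, so that they become disjoint. We obtain a family of nodal curves. The section $\sigma$ has order zero along every exceptional divisor, so the normalized cover is branched only along the disjoint sections. It is therefore a family of nodal curves, again denoted by $\yy\to B$.

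The point $z_\rho$ has residue field $F=k(\xx^m)$. Its local ring has regular parameters $\delta_1,\ldots,\delta_m$, where $\delta_i$ is an equation of $x_i=x'_{\rho(i)}$. The construction gives the following description of the fibre at $z_\rho$, which is the same for every $\rho$.
\begin{itemize}
\item It contains $\ell$ copies $\xx_a=\gamma^a\xx_0$ of $\xx_F$, and all the $U_s$ meet $\xx_0$. The other components are projective lines.
\item For each $(i,j)$, there is a line $T_{ij}$ above the last exceptional line. In the dual graph it is joined to each $\xx_a$ by a path of $q^j$ edges, attached to $\xx_a$ at $\Phi^jx_i$.
\item At each node of these paths there are local coordinates whose product is $\delta_i$.
\end{itemize}

Let $\Pi_{ij}$ be the path from $\xx_0$ through $T_{ij}$ to $\xx_1$, and choose the reference orientation to follow these paths. Define another orientation $O_0$ as follows. Direct $\Pi_{i0}$ towards $\xx_1$ when $i>\lfloor m/2\rfloor$, direct every other $\Pi_{ij}$ towards $\xx_0$, and direct the remaining paths away from the $T_{ij}$.

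Every line has exactly one incoming edge in $O_0$. Hence some integral combination $D_0$ of the points $\gamma^aU_1$ specializes into $\PP_{O_0}$. For $v\ge1$, write $v=nr+n'$ with $0\le n'<r$, and put
$$D_v=D_0+nU+n'(U_1-\gamma U_1).$$
This divisor has degree $G-1$ and does not depend on $\rho$.

For a vector $h=(h_1,\ldots,h_m)$ of positive integers, set
$$v(h)=\sum_{i=1}^m\sum_{j\in S}\lfloor h_i/q^j\rfloor,\qquad n_h=\lcm(h_1,\ldots,h_m),\qquad t_i=n_h/h_i.$$
Let $R_{\rho,h}$ be the ring of the monomial valuation of $K$, centred at $z_\rho$, that gives $\delta_i$ the value $t_i$. The $t_i$ have no common factor. The residue field is the fraction field of the group algebra $F[\Lambda]$, where
$$\Lambda=\Big\{n\in\Z^m:\sum n_it_i=0\Big\}.$$
Let $w_i$ be the residue of the unit $\delta_1^{h_1}/\delta_i^{h_i}$.

\begin{prop}\label{special}
The class of $D_{v(h)}$ extends to a point of $\Pic^{G-1}$ over $R_{\rho,h}$. Its reduction lies in $\PP_{O_h}$, for an orientation $O_h$ that agrees with $O_0$ on the paths $\Pi_{i0}$. The reduction has the form $\tau\MM_h$, where:
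\begin{enumerate}[\rm(i)]
\item $\MM_h$ is defined over $F$, and $\MM_h|_{\xx_0}$ is a constant class minus $\sum n_{ij}\Phi^jx_i$, with $|n_{ij}-h_i/q^j|<1$;
\item $\tau_e=w_i$ on the first and last edges of each $\Pi_{ij}$, and $\tau_e=1$ elsewhere.
\end{enumerate}
\end{prop}

\begin{proof}
On each half of $\Pi_{ij}$, assign to the $q^j$ edges integers
$$s_e\in\{\lfloor h_i/q^j\rfloor,\ \lfloor h_i/q^j\rfloor+1\}$$
with sum $h_i$. Put $s_e=0$ on all other edges.

Next assign a Laurent monomial $\psi_\Gamma$ to each component. Take $\delta_1^{-h_1}$ on $\xx_0$ and $\delta_1^{h_1}$ on $\xx_1$. At the inner vertices of $\Pi_{ij}$, take the powers of $\delta_i$ whose exponents increase by $s_e$ along each edge and vanish at $T_{ij}$. Take $1$ elsewhere. For an edge $e$ from $\Gamma$ to $\Gamma'$, we then have
$$\psi_{\Gamma'}/\psi_\Gamma=\delta_i^{s_e}\tilde\tau_e,$$
where $\tilde\tau_e$ is a unit of $R_{\rho,h}$ with the residue $\tau_e$ given in (ii).

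At the node $e$, let $\zeta,\zeta'$ be the coordinates along $\Gamma,\Gamma'$, with $\zeta\zeta'=\delta_i$. Consider the invertible fractional ideal that is trivial on the generic fibre, is generated by $\psi_\Gamma$ along the smooth part of $\Gamma$, and is generated at $e$ by
$$\psi_\Gamma\,\zeta^{s_e}=\tilde\tau_e^{-1}\,\psi_{\Gamma'}\,\zeta'^{\,-s_e}.$$
The edge $e$ contributes $-s_e\cdot e$ to its restriction to $\Gamma$, and $s_e\cdot e$ to its restriction to $\Gamma'$. Its gluing maps are maps defined over $F$, rescaled by the $\tau_e$. (The opposite convention for the action inverts every $\tau_e$, which will not matter.) Tensoring $\OO(D_{v(h)})$ with this ideal gives an extension satisfying (i) and (ii).

It remains to find the degrees. The parts $\lfloor h_i/q^j\rfloor$ of the $s_e$ move a total degree $v(h)$ from $\xx_0$ to $\xx_1$, which restores the degrees of $D_0$. Each edge with the larger value of $s_e$ moves one further unit in the direction of $\xx_1$. Such edges occur only for $j>0$, where $O_0$ points towards $\xx_0$. Reversing them gives $O_h$.
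\end{proof}

\section{Upper bounds for the number of points and for the genus}

The simplest use of Proposition \ref{hodge} takes $C=\xx$.

\begin{thm}\label{points}
If the minimal polynomial of $\Phi$ on $J[\ell]$ has degree $d$, then
$$N_1\le1+q+\cdots+q^{d+1}.$$
If $q$ is odd and $J[2]\subseteq J(\fq)$, then $N_1\le q^2+1$.
\end{thm}

\begin{proof}
We may assume that there is a point $x_0\in\xx(\fq)$. Let $P_0\in\Z[T]$ be monic, with $P_0(\Phi)=0$ on $J[\ell]$. Then $P_0(\Phi)=\ell\varepsilon$ for an endomorphism $\varepsilon$ of $J$. Write $(1-T)P_0=\sum b_jT^j$. The divisor $\sum b_j\Phi^jx$ has class $\ell\eta(x)$, where
$$\eta(x)=\varepsilon(1-\Phi)(x-x_0).$$
Form the cover \eqref{root}, with $r=1$ and $u_1\notin\xx(\fq)$. At each $t\in\xx(\fq)$, both the divisor and $\eta$ vanish, and all the branch points equal $t$. So $t$ is split and $c(t)\le1$. Proposition \ref{hodge} gives $N_1\le\sum_{\ell\nmid b_j}q^j$. Take for $P_0$ a lift of the minimal polynomial for the first assertion, and $T-1$ for the second.
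\end{proof}

To bound the genus, we use the divisors $D_v$ to construct curves in $B$ that have many split points compared with their degree. Assume $g\ge m$, and put
$$Q=\sum_{j\in S}q^j,\qquad\lambda=\sum_{j\in S}q^{-j},\qquad\mu=1-\sum_{j\in S,\ j>0}q^{-j/2}.$$
Assume also that $\mu>0$.

We first choose a linear system, once and for all. Take $\PP$ to contain the generic fibre and every $\PP_O$ above every $z_\rho$. Choose $c,c',c''\in J(k)^\ell$, with sum zero, such that no $\MM_h$ lies on $W(O,c)$, $W(O,c')$ or $W(O,c'')$ for any $O\sim O_h$. This excludes countably many proper closed subsets, so it is possible over $k$.

Choose also $\xi_0=0,\xi_1,\ldots,\xi_n\in J(k)$ such that the divisors
$$t_{c_0+\xi_i}^*W_\xx+t_{c'_0-\xi_i}^*W_\xx$$
have no common point. They are linearly equivalent, and define a $k$-morphism $\varphi:\Pic^{g-1}(\xx)\to\mathbb P^n$ with $\varphi^*\OO(1)\equiv2W_\xx$. Regard the $\xi_i$ as elements of the factor $a=0$ of $J(k)^\ell$.

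For each $\rho$ and each $\PP_O$, Proposition \ref{theta} provides two finite sets of sections:
\begin{enumerate}[\rm(a)]
\item those attached to $(c,c',c'')$ and to the various $O'\sim O$;
\item those attached to $(c+\xi_i,c'-\xi_i,c'')$ and to $O'=O^+$.
\end{enumerate}
The sections in (b) have the same weight, so their ratios descend to the proper variety $\PP_O/\T$. Comparing divisors, we may scale them by elements of $F^*$ so that they define the map $\varphi\circ b_{O^+,0}$. After clearing a common denominator, all the sections in (a) and (b) lift to $M$.

Let $V\subset M$ be the $k$-span of these lifts and of finitely many elements that span $M\otimes K$. This space has finite dimension and does not depend on $h$. It embeds the generic fibre of $\PP$ in a projective space. Evaluating at $D_v$ gives a $K$-point of that space, that is, a rational map from $B$.

Let $H$ be a large integer. Implied constants below may depend on everything except $H$, $h$ and $v$. Fix $v$, and consider the vectors $h\in[1,H]^m$ with $v(h)=v$. No two of them are proportional, so the valuations $R_{\rho,h}$ are distinct. Choose a normal projective model $\overline B$ of $K$, mapping to $\xx^{2m}$, on which the rational map above is a morphism and each $R_{\rho,h}$ is the local ring of a prime divisor $E_{\rho,h}$. Let $L$ be the pullback of $\OO(1)$ to $\overline B$.

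\begin{prop}\label{weights}
For each such $\rho$ and $h$,
$$L^{2m-1}\cdot E_{\rho,h}\ \ge\ \frac{2^{2m-1}(m!)^2\mu^{2m}(g)_m}{m^2\,n_h}\Big(\prod_ih_i^3-O(H^{3m-1})\Big).$$
\end{prop}

\begin{proof}
Write $E=E_{\rho,h}$. By Proposition \ref{special}, $D_v$ gives a point of $\PP$ over $R_{\rho,h}$. After trivializing $\OO(3W)$ there, the values of the elements of $V$ lie in $R_{\rho,h}$. The sections in (a) for $\PP_{O_h}$ take unit values, and so does the section in (b) with $\xi_0=0$. Hence the residues of the values generate $L|_E$.

The residues from (a) and from (b) span two subsystems. On a modification of $E$, their moving parts $L_1$ and $L_2$ have no base points, and $L-L_1$ and $L-L_2$ are effective. Moreover, $L_2$ is the pullback of $N\equiv2b^*W_\xx$ under $E\to\xx^m$, where $b:\xx^m\to\Pic^{g-1}(\xx)$ is the morphism $b_{O^+,0}(\MM_h)$. Since $L$, $L_1$ and $L_2$ are nef,
\begin{equation}\label{product}
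L^{2m-1}\cdot E\ \ge\ L_1^{m-1}L_2^m\ =\ (L_1^{m-1}\cdot E_F)\,(N^m),
\end{equation}
where $E_F$ is the generic fibre over $\xx^m$.

Consider the first factor. For each $I\subseteq\{1,\ldots,m\}$ of size $\lfloor m/2\rfloor$, modify $O_h$ by directing $\Pi_{i0}$ towards $\xx_0$ exactly when $i\in I$. These orientations are all equivalent. By Proposition \ref{special}(ii), the corresponding residues are, up to a common factor,
$$f_I\prod_{i\in I}w_i^{\pm2},\qquad f_I\in F^*,$$
with the same sign for all $I$. The degree of a system of monomials is the normalized volume of its Newton polytope with respect to $\Lambda$. Here the polytope is, up to sign and translation, the image of the hypersimplex
$$\Big\{n\in[0,1]^m:\sum n_i=\lfloor m/2\rfloor\Big\}$$
under $(n_i)\mapsto(2h_in_i)$.

For $m\ge2$, the normalized volume of the hypersimplex is the largest of the $m-1$ Eulerian numbers with sum $(m-1)!$ \cite{St}. For $m=1$ it is $1$. In both cases it is at least $m!/m^2$.

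The lattice $\bigoplus h_i\Z$ has index $\prod h_i$ in $\Z^m$, and its image under $n\mapsto\sum n_it_i$ has index $n_h$ in $\Z$. So its intersection with $\Lambda$, which is $\{(h_in_i):\sum n_i=0\}$, has index $\prod h_i/n_h$ in $\Lambda$. It follows that
\begin{equation}\label{toric}
L_1^{m-1}\cdot E_F\ \ge\ \frac{m!}{m^2}\cdot\frac{2^{m-1}\prod h_i}{n_h}.
\end{equation}

For the second factor, $b$ is a translate of $-\sum n'_{ij}\Phi^jx_i$, where $n'_{ij}=h_i/q^j+O(1)$. For endomorphisms $\alpha_i$ of $J$, the K\"unneth decomposition shows that $\big((\sum\alpha_ix_i)^*\Theta\big)^m$ is a polynomial, homogeneous of degree two in each $\alpha_i$. Put $\beta=\sum_{j\in S}q^{-j}\Phi^j$, and let $\pi:\xx^m\to J$ be an Abel--Jacobi map. Then
$$N^m=2^m\,(\pi^*\beta^*\Theta)^m\prod h_i^2+O(H^{2m-1}).$$
The eigenvalues of $\Phi$ have absolute value $\sqrt q$, and its Rosati adjoint is $\Phi^\dagger=q\Phi^{-1}$. Hence the eigenvalues of $\beta^\dagger\beta$ are at least $\mu^2$, and $\beta^*\Theta-\mu^2\Theta$ is nef. Poincar\'e's formula gives $(\pi^*\Theta)^m=m!\,(g)_m$. Therefore
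\begin{equation}\label{abelian}
N^m\ \ge\ 2^m\mu^{2m}\,m!\,(g)_m\prod h_i^2-O(H^{2m-1}).
\end{equation}
Substitute \eqref{toric} and \eqref{abelian} into \eqref{product}.
\end{proof}

\begin{thm}\label{general}
With the notation above, if $\mu>0$, then for all $m,r\ge1$
\begin{equation}\label{mr}
(g)_m\ \le\ \frac{2m^2}{3}\cdot\frac{(2m)!}{(m!)^3}\cdot\ell^{\kappa+r-1}\Big(\frac{3\lambda^2Q\,m^2}{\mu\,r}\Big)^{2m}.
\end{equation}
\end{thm}

\begin{proof}
We may assume $g\ge m$. On $[1,H]^m$, the function $v(h)$ takes positive integer values not exceeding $\lambda mH$, and it takes each value at most $H^{m-1}$ times. Choose $v\le\lambda mH$ with
\begin{equation}\label{pigeon}
\sum_{v(h)=v}\ \prod_ih_i^3\ \ge\ \frac{(H^4/4)^m}{\lambda mH},
\end{equation}
and form $\overline B$ and $L$ for this $v$. Let $Z$ be the $1$-cycle cut out by $2m-1$ general members of $|L|$. We shall bound the degree of $Z$ from above and its split points from below.

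\smallskip
\emph{The degree of $Z$.} Let $C$ be a normalized component of the geometric generic fibre of one of the projections $\overline B\to\xx^{2m-1}$. Let $\nu_C$ be its degree over the remaining factor $\xx$. For each projection, the $\nu_C$ add up to $\nu$.

On $C$, the degrees of the branch points add up to $Q\nu_C$, so $\|U\|^2\le2rQ\nu_C$ by Proposition \ref{hodge}. The degree of $L$ on $C$ is the value at $D_v$ of a fixed Weil height attached to $3W$. By Theorem \ref{NT},
$$L\cdot C=\tfrac32(v/r)^2\|U\|^2+O(v)\le e\,\nu_C,\qquad e=\frac{3Q\lambda^2m^2H^2}{r}+O(H).$$
Proposition \ref{bezout} now gives
\begin{equation}\label{upper}
Z\cdot(A_1+\cdots+A_{2m})\le(2m)!\,e^{2m-1}\nu .
\end{equation}

\smallskip
\emph{The split points of $Z$.} As $|L|$ has no base points, $Z$ avoids any prescribed closed subset of codimension two, and has no component in any prescribed divisor. We may therefore assume that the generic point of each component lies in $B$ and has distinct branch points. We may also assume that $Z$ meets each $E_{\rho,h}$ only at points where:
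\begin{itemize}
\item $\overline B$ is smooth, and no other of these divisors passes;
\item the birational map to $B$ is defined, and takes $E_{\rho,h}$ into the closure of $z_\rho$;
\item each $\delta_i$ is a unit times the $t_i$-th power of an equation of $E_{\rho,h}$.
\end{itemize}

Let $t$ be a branch of $Z$ meeting $E_{\rho,h}$ with multiplicity $n$. Then $t$ is split. The branch points collide there in the pairs $\Phi^jx_i,\ \Phi^jx'_{\rho(i)}$, with multiplicities $q^jt_in$. Hence
$$\frac1{c(t)}=\frac{n\,n_h}{\lambda\sum h_i}\ge\frac{n\,n_h}{\lambda mH}.$$
Sum over all these branches, with the multiplicities of the components of $Z$, and over all $h$ and the $m!$ permutations $\rho$. Proposition \ref{weights} and \eqref{pigeon} give
\begin{equation}\label{lower}
\sum_t\frac1{c(t)}\ \ge\ \frac{(m!)^3\mu^{2m}(g)_m}{2\lambda^2m^4}\,H^{4m-2}-O(H^{4m-3}).
\end{equation}

On the other hand, Proposition \ref{hodge} applies to the normalization of each component of $Z$, and gives
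$$\sum_t\frac1{c(t)}\le\frac Qr\,Z\cdot(A_1+\cdots+A_{2m}).$$
Combine this with \eqref{nu}, \eqref{upper} and \eqref{lower}, divide by $H^{4m-2}$, and let $H\to\infty$.
\end{proof}

We can now prove the principal result. Put $q_*=\max\{q,16\}$.

\begin{thm}\label{main}
There is an absolute constant $C$ with the following property. Let $\xx$ be a curve of genus $g$ over $\fq$, let $\ell\ne p$ be a prime, and let $P\in\F_\ell[T]$ be nonzero of degree $d$. If $P(\Phi)$ has rank $\kappa$ on $J[\ell]$, then
$$g\le C\,q_*^{2d}\,(\log\ell)^3\,(\kappa+1).$$
If $\kappa=0$, then $g\le C\,q_*^{2d}$.
\end{thm}

\begin{proof}
If $q\le4$, pass to the extension $\F_{q^n}$ with $q^n\in\{8,9,16\}$. Replace $P$ by the polynomial $P_n$ of degree $d$ whose roots are the $n$-th powers of those of $P$. The rank does not increase, because $P(T)$ divides $P_n(T^n)$. So we may assume $q\ge5$. As $\Phi$ is invertible on $J[\ell]$, we may also divide $P$ by a power of $T$ and lift it to $\Z[T]$ in the form fixed in Section 3. Then
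$$Q\le\tfrac54q^d,\qquad\lambda\le\tfrac54,\qquad\mu\ge1-\frac1{\sqrt5-1}>\tfrac16.$$

The choice $m=r=1$ in \eqref{mr} gives
\begin{equation}\label{m1}
g\le12\,\ell^\kappa(\lambda^2Q/\mu)^2,
\end{equation}
which proves the second assertion.

For the first, take $r=\kappa+1$ and $m=\lceil r\log\ell\rceil\le2r\log\ell$. Then
$$\ell^{\kappa+r-1}\le8^m,\qquad \frac{2m^2}3\le2^m,\qquad\frac{(2m)!}{(m!)^3}\le\Big(\frac{11}m\Big)^m.$$
If $g\ge m$, then $(g)_m\ge(g-m)^m$. Taking $m$-th roots in \eqref{mr}, we find in all cases that
$$g\le m+1584\,(\lambda^2Q/\mu)^2\,m^3/r^2,$$
and the result follows.
\end{proof}

\begin{cor}\label{finite}
If $J[\ell]\subseteq J(\fq)$ for some prime $\ell\ne p$, then
$$g\le\frac{12\,(q+1)^6}{q^3(\sqrt q-1)^2}.$$
In particular, only finitely many curves over $\fq$ have this property.
\end{cor}

\begin{proof}
For $P=T-1$ we have $\kappa=0$, $Q=q+1$, $\lambda=1+1/q$ and $\mu=1-q^{-1/2}$. As $\mu>0$, inequality \eqref{m1} holds for every $q$.
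\end{proof}

\begin{cor}\label{generators}
There is an absolute constant $c>0$ such that, for every curve over $\fq$, the group $J(\fq)$ is generated by at most
$$\Big(2-\frac c{q^2(\log q)^3}\Big)g+1$$
elements.
\end{cor}

\begin{proof}
It suffices to bound the rank at each prime. The $p$-rank is at most $g$. If $\ell\nmid q(q-1)$, the rational $\ell$-torsion is isotropic for the Weil pairing, so its rank is again at most $g$. Otherwise $\ell<q$, and $\rk_\ell J(\fq)=2g-\kappa$ for $P=T-1$. Apply Theorem \ref{main}.
\end{proof}

\begin{cor}\label{division}
For every $\ell\ne p$, the minimal polynomial of $\Phi$ on $J[\ell]$ has degree at least $\frac12\log_{q_*}(g/C)$. The same lower bound holds for the degree $[\fq(J[\ell]):\fq]$.
\end{cor}

\begin{proof}
Apply the case $\kappa=0$ of Theorem \ref{main} to the minimal polynomial, and to $T^n-1$, where $n=[\fq(J[\ell]):\fq]$.
\end{proof}

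\begin{rem}
By Corollary \ref{finite}, a curve of genus $g$ over a number field whose Jacobian has all of its $2$-torsion rational has bad reduction at every odd prime of norm less than $c\sqrt g$, where $c>0$ is absolute.
\end{rem}

\section{Examples}

The examples below show how much room for improvement the bounds of Section 4 leave.

\begin{ex}
Let $q$ be odd, and consider the curve
$$y^2=x^{q^d}-x$$
over $\fq$, of genus $(q^d-1)/2$. The group $J[2]$ is generated by differences of Weierstrass points, all of which are defined over $\F_{q^d}$. So $\Phi^d-1$ vanishes on $J[2]$. Hence the factor $q_*^{2d}$ in Theorem \ref{main} cannot be replaced by anything of smaller order than $q^d$. For odd $q>16$, Corollary \ref{division} is asymptotically sharp up to a factor of $2$.
\end{ex}

\begin{ex}
Let $q$ be a square. On the Jacobian of the Hermitian curve
$$x^{\sqrt q+1}+y^{\sqrt q+1}=1,$$
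we have $\Phi=-\sqrt q$. Thus $J[\ell]$ is rational for every $\ell\mid\sqrt q+1$. Here $g=(q-\sqrt q)/2$ and $N_1=q^{3/2}+1$, while Corollary \ref{finite} and Theorem \ref{points} bound both quantities by $O(q^2)$.
\end{ex}

\begin{ex}
The coefficient of $g$ in Corollary \ref{generators} cannot be replaced by a constant smaller than $2$ that is independent of $q$. Let $q\ge25$ be an odd square. Take curves $\xx'$ over $\fq$ of genus $g'\to\infty$, with $N'=(\sqrt q-1+o(1))g'$ rational points \cite{Ih}.

The space $\Pic(\xx')(\fq)/2$ has dimension at most $2g'+1$. So the sum of some $n\ge N'-2g'-1$ distinct rational points is twice a rational divisor class. Let $\xx$ be a double cover of $\xx'$ branched exactly at these points. Then $2g=4g'-2+n$.

Suppose that a combination of the ramification points is linearly equivalent to a pullback. The function realizing the equivalence is an eigenvector of the involution, so all the coefficients have the same parity. Hence $J(\fq)$ has $(\Z/2)^{n-2}$ as a subquotient, and
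$$\rk_2J(\fq)\ \ge\ 2g-4g'\ \ge\ \Big(2-\frac8{\sqrt q+1}-o(1)\Big)g .$$
For odd squares $q$, the best saving in Corollary \ref{generators} therefore lies between constant multiples of $q^{-2}(\log q)^{-3}$ and $q^{-1/2}$.
\end{ex}

\begin{ex}
Let $q$ be odd, and let $E$ be the elliptic curve $y^2=x^3-x$. For every $g$, the principally polarized abelian variety $E^g$ has all of its $2$-torsion rational. Thus Theorem \ref{main} has no analogue for abelian varieties in general.
\end{ex}

\end{document}
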